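# Heights on ball quotients and bounding torsion under the abc conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider polarized abelian varieties on which an imaginary quadratic order acts with signature $(n,1)$. Their moduli spaces are quotients of the complex $n$-ball. We show that the abc conjecture for algebraic numbers of bounded degree implies the generalized Szpiro inequality for these varieties, for every $n$. Under the same hypothesis they satisfy the strong Uniform Boundedness Conjecture and the Lang–Silverman conjecture. The geometric input is unconditional: a dense set of sub-balls occur as multiple components of fibres of maps to a CM elliptic curve.

## §0 Introduction

Let $M\subset\mathbb C$ be an imaginary quadratic field and $\mathcal O$ an order of $M$. Over a subfield of $\mathbb C$ containing $M$, consider an abelian variety $A$, a ring homomorphism $\iota:\mathcal O\to\operatorname{End}(A)$, and a polarization $\lambda$ whose Rosati involution sends $\iota(a)$ to $\iota(\bar a)$. The triple $(A,\iota,\lambda)$ has *signature* $(r,s)$ if $\iota(a)$ acts on $\operatorname{Lie}A$ with $r$ eigenvalues $a$ and $s$ eigenvalues $\bar a$. We call it a *Picard triple* if $s\le 1$.

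An abelian variety $A$ over a number field, with a polarization $\lambda$ of $A_{\overline{\mathbb Q}}$, is *of Picard type* if it underlies a Picard triple over $\overline{\mathbb Q}$. This property is preserved by Galois conjugation, since $\iota$ may be replaced by its conjugate.

Triples of signature $(n,1)$ are parametrized by quotients of the complex ball of dimension $n$. Examples are the squares of elliptic curves ($n=1$) and the Jacobians of the curves $y^3=f(x)$, with $f$ squarefree of degree $4$ ($n=2$) or of degree $5$ or $6$ ($n=3$).

This paper is concerned with the following case of the generalized Szpiro conjecture.

**Problem 0.1.** *Let $A/K$ be of Picard type. Is its stable Faltings height $h_F(A)$ bounded linearly by the logarithms of its conductor and of the discriminant of $K$?*

For $n=1$ the moduli spaces are curves, and a positive answer follows from the abc conjecture by Belyi's theorem (cf. [El]). For $n\ge2$ the answer is predicted by Vojta's conjecture in dimension $n$. The usual ways of applying abc are not available there. The moduli spaces carry no non-constant units, and in general no map from them to a hyperbolic curve is known. We show that abc is nevertheless sufficient.

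For a number field $K$ with discriminant $\Delta_K$, and $t\in K\setminus\{0,1\}$, put
$$
\operatorname{disc}(K)=\frac{\log|\Delta_K|}{[K:\mathbb Q]},\qquad \operatorname{cond}_K(t)=\frac1{[K:\mathbb Q]}\sum_v\log Nv .
$$
The sum is over the primes $v$ at which $t$ reduces to $0$, $1$ or $\infty$. We use abc in its usual form for points of bounded degree (cf. [Vo]).

**Hypothesis (abc).** *For every $d\ge1$ and $\varepsilon>0$ there is $C$ such that the absolute logarithmic height satisfies*
$$
h(t)\le(1+\varepsilon)\bigl(\operatorname{disc}(K)+\operatorname{cond}_K(t)\bigr)+C
$$
*whenever $[K:\mathbb Q]\le d$ and $t\in K\setminus\{0,1\}$.*

It is enough to assume this for $K=\mathbb Q(t)$, because the right side does not decrease when $K$ is enlarged. Our answer to Problem 0.1 is the following.

**Theorem 0.2** (cf. Theorem 3.3). *Assume (abc). Let $(A,\lambda)$ be of Picard type over $K$, with $\dim A\le g$, $\deg\lambda\le\delta$ and $[K:\mathbb Q]\le d$. Then*
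$$
h_F(A)\le c\Bigl(1+\log|\Delta_K|+\sum_{v\ \mathrm{bad}}\log Nv\Bigr),
$$
*where $c$ depends only on $\mathcal O,g,\delta,d$.*

The motivation is the strong Uniform Boundedness Conjecture (sUBC). It asserts that $\#A(K)_{\rm tors}$ is bounded in terms of $\dim A$ and $[K:\mathbb Q]$. For elliptic curves this is Merel's theorem [Me]. Nguyen and Saito [NS] proved an analogue for elliptic curves over complex function fields, with the gonality in place of the degree. Abramovich [Ab] sharpened their bound, and Looper and Yap [LY] recently proved this analogue in every dimension. Over number fields the conjecture is open in every dimension $\ge2$. Theorem 0.2 gives it for complete moduli spaces of arbitrarily large dimension.

**Theorem 0.3 (sUBC and Lang–Silverman for Picard type)** (cf. Theorem 4.3). *Assume (abc). There is $C=C(\mathcal O,g,\delta,d)$ such that every non-zero $(A,\lambda)/K$ as in Theorem 0.2 has the following properties.*

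1. $\#A(K)_{\rm tors}\le C$.
2. *If $P\in A(K)$ and $\mathcal O\cdot P$ is Zariski dense in $A$, then the Néron–Tate height satisfies $\hat h_\lambda(P)\ge C^{-1}\max(1,h_F(A))$.*

No assumption is made on the reduction of $A$ or on its other endomorphisms. For instance, (abc) bounds the torsion of the Jacobians of all Picard curves over all fields of degree $d$ by a constant depending only on $d$.

Both theorems are conditional. According to [EIP], a recent preprint of OpenAI gives a proof of an effective abc conjecture for points of bounded degree. We have not examined that preprint. If it establishes (abc), then Theorems 0.2 and 0.3 hold unconditionally. We do not obtain sUBC for arbitrary abelian varieties (see Remark 2.2).

The paper is organized as follows. In §1 we show that (abc) bounds the height with respect to a *multiple* component of a fibre of a map to an elliptic curve. In §2 we prove the "Double Fibre Theorem 2.1", which is the main new idea. We start from one map of a ball quotient to a CM elliptic curve and take a linear combination of its transforms under a complex reflection of infinite order. The combination vanishes doubly along the mirror. In §3 we show that these mirrors control the whole height outside a proper closed subset, which Hecke correspondences then remove. In §4 we deduce Theorem 0.3, using the Bad Reduction Lemma 5.1 proved in §5. Sections 2 and 5 do not use (abc).

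We now describe the closest earlier work. Cadoret and Tamagawa [CT] bounded the $\ell$-primary torsion, for fixed $\ell$, in one-parameter families. Dimitrov and Ramakrishnan [DR1], [DR2] applied Faltings' theorem to Albanese varieties of ball quotients. They obtained finiteness of rational points, and uniform $\ell$-primary results for semistable abelian threefolds of Picard type. These results are unconditional, but they treat one prime $\ell$ at a time.

Several ingredients come from elsewhere.

- The structure of the Albanese variety is due to Murty and Ramakrishnan [MR] and to Liu [Li].
- Lemma 1.2 combines the method of Elkies [El] and Granville [Gr] with the arithmetic use of multiple fibres, as in [DG].
- Hecke correspondences are used to remove exceptional sets in [UY].
- That a Szpiro inequality controls torsion and small points goes back to Frey [Fr] and Hindry–Silverman [HS]. For higher dimension see [LY] and Gao–Gu [GG].

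We claim no novelty for the principle behind §§4–5. We give proofs there because we need a version without semistability which survives Weil restriction.

## §1 Some results on heights and ball quotients

All number fields are subfields of $\mathbb C$. For a finite set $S$ of rational primes put
$$
\rho(S)=1+\sum_{\ell\in S}\log\ell .
$$
We write $h_Z$ for a Weil height attached to a divisor $Z$. An *ample height* is a Weil height attached to an ample divisor, normalized to be $\ge1$. The following facts are standard ([BG], [ST], [Si], [Fa]).

**Lemma 1.1.**

1. *If $[K:\mathbb Q]\le d$ and $K$ is unramified outside $S$, then $\operatorname{disc}(K)\le c(d)\rho(S)$.*
2. *Let $A/K$ have good reduction outside $S$. Then $K(A[m])/K$ has degree bounded in terms of $m$ and $\dim A$, and is unramified outside $S$ and the primes dividing $m$. All endomorphisms and polarizations of $A_{\overline{\mathbb Q}}$ are defined over $K(A[3])$.*
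3. *The height $h_F$ is additive in products and bounded below in each dimension. An isogeny of degree $e$ changes it by at most $\frac12\log e$.*
4. *Let $X$ be a projective variety over $\overline{\mathbb Q}$ with an ample height $h_X$. Let $(A_x)$ be a polarized abelian scheme over an open subset $U\subset X$. Then $h_F(A_x)\le c\,h_X(x)$ on $U(\overline{\mathbb Q})$ for some $c$.*

The next lemma is the only place where (abc) is applied directly.

**Lemma 1.2.** *Assume (abc). Let $X$ be a smooth projective variety with an ample height $h_X$. Let $\psi:X\to E$ be a non-constant morphism to an elliptic curve, and $Z$ an effective divisor with $\psi^*(0)\ge2Z$. Suppose that all of these are defined over a number field $k$. Then for every $d$ and $\varepsilon>0$ there is $C$ such that*
$$
h_Z(x)\le\varepsilon h_X(x)+2\operatorname{disc}(K)+C
$$
*for all $K\supset k$ with $[K:\mathbb Q]\le d$ and all $x\in X(K)$ with $\psi(x)\ne0$.*

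*Proof.* By Belyi's theorem there is $\beta:E\to\mathbb P^1$ over $k$, unramified outside $\{0,1,\infty\}$, which sends the origin into this set. Let $b=\deg\beta$. By the Riemann–Hurwitz formula, the reduced preimage of $\{0,1,\infty\}$ is $(0)+D$ with $\deg D=b-1$.

Spread everything out to smooth projective models over $\mathcal O_k[1/m]$. For $0\ne y\in E(K)$ and a prime $v\nmid m$, let $n_v(y)$ be the intersection number of $y$ with the zero section. Put
$$
N_1(y)=\frac1{[K:\mathbb Q]}\sum_{v\nmid m}\min(1,n_v(y))\log Nv ,
$$
and let $h_0\ge0$ be a height attached to $(0)$.

Outside the support of $(0)+D$ we have $\operatorname{cond}_K(\beta(y))\le N_1(y)+h_D(y)+O(1)$. For $0<\eta\le1$, comparison of heights on a curve gives
$$
h(\beta(y))\ge(b-\eta)h_0(y)-O(1),\qquad h_D(y)\le(b-1+\eta)h_0(y)+O(1).
$$
Also $N_1\le h_0+O(1)$. So (abc), applied to $\beta(y)$ with $\eta$ in place of $\varepsilon$, gives
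$$
h_0(y)-N_1(y)\le(b+3)\eta\,h_0(y)+2\operatorname{disc}(K)+O(1).\tag{1.1}
$$
After enlarging the constant, this also holds on the finite support of $D$.

Now take $y=\psi(x)$. For $v\nmid m$, let $i_v$ be the intersection number of $x$ with $Z$. Since $n_v(y)\ge2i_v$ and $i_v$ is a non-negative integer,
$$
i_v\le n_v(y)-\min(1,n_v(y)).
$$
At the places dividing $m\infty$, the local height of $x$ for $Z$ is at most that of $y$ for $(0)$, up to a bounded term. Summing over all places gives $h_Z(x)\le h_0(y)-N_1(y)+O(1)$. Finally $h_0(\psi(x))=O(h_X(x))$, so the lemma follows from (1.1) with $\eta$ small. ∎

We next recall the moduli spaces ([Sh]). Fix $n\ge2$ and $\delta$, and let $m$ be a multiple of $3$. Triples of signature $(n,1)$ with $\deg\lambda\le\delta$ and a basis of $A[m]$ have a fine moduli space of finite type over $M$. Its geometric components have the form
$$
Y_m=\Gamma(m)\backslash\mathbb B .
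$$
Here $V$ is a Hermitian $M$-vector space of signature $(n,1)$ with an $\mathcal O$-lattice $\Lambda$. The ball $\mathbb B$ is the set of negative lines in $V_{\mathbb R}=V\otimes_M\mathbb C$. The group $\Gamma(m)\subset U(V)$ consists of the automorphisms of $\Lambda$ that are trivial modulo $m$.

A point $z\in\mathbb B$ corresponds to $A_z=V_{\mathbb R}/\Lambda$, with complex structure $i$ on $z^\perp$ and $-i$ on $z$. Each $\gamma\in U(V)$ induces a morphism $Y_{m'}\to Y_m$ over $\overline{\mathbb Q}$ when $m'$ is sufficiently divisible. A fixed integer multiple of $\gamma$ is an isogeny $A_z\to A_{\gamma z}$ for every $z$.

The group $\Gamma(m)$ is neat. So $Y_m$ has a canonical smooth projective toroidal compactification $X_m$, defined over a number field ([AMRT], [Pi]). The map $X_m\to X_3$ is a finite Galois covering which is étale over $Y_3$.

From now until Theorem 3.3 we fix $V$ and $\Lambda$. Let $E=\mathbb C/\mathcal O_M$, where $\mathcal O_M$ is the maximal order.

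**Theorem 1.3** ([Ka], [MR], [Li]). *For some $m_0$ there is a non-constant morphism $Y_{m_0}\to E$ over $\overline{\mathbb Q}$.*

Indeed, the Albanese variety of $X_m$ is non-zero when $m$ is sufficiently divisible. By [Li, Theorem 4.18 and Corollary 4.20], it is isogenous to a product of CM abelian varieties whose CM types are induced from $M$. Over $\overline{\mathbb Q}$ it is therefore isogenous to a power of $E$.

## §2 Double fibre theorem

Let $\mathcal P\subset V_{\mathbb R}$ be the connected open set of positive vectors. For $v\in\mathcal P$, let $\mathbb B_v\subset\mathbb B$ be the set of negative lines orthogonal to $v$. It is a ball of dimension $n-1$.

**Theorem 2.1.** *There is a dense open subset $\Omega\subset\mathcal P$ with the following property. For each $v\in V\cap\Omega$ there are a level $m$ and a non-constant morphism $\psi:X_m\to E$ over $\overline{\mathbb Q}$ such that the Zariski closure $Z'_v$ of the image of $\mathbb B_v$ in $X_m$ is a prime divisor and*
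$$
\psi^*(0)\ge2Z'_v .
$$

*Proof.* Lift the morphism of Theorem 1.3 to a non-constant holomorphic function $\phi:\mathbb B\to\mathbb C$. Choose $u\in M$ with $u\bar u=1$ which is not a root of unity. For $v\in\mathcal P$, let $r_v$ be the unitary map which multiplies $v$ by $u$ and fixes $v^\perp$. Put
$$
\psi_v=\phi\circ r_v^2-(1+u)\,\phi\circ r_v+u\,\phi .\tag{2.1}
$$

Every point of $\mathbb B$ can be written $[w+tv]$, with $w$ negative and orthogonal to $v$. In these coordinates $\mathbb B_v$ is given by $t=0$, and $r_v$ acts by $t\mapsto ut$. If $\phi([w+tv])=\sum_{j\ge0}\phi_j(w)t^j$, then
$$
\psi_v([w+tv])=\sum_{j\ge2}(u^j-1)(u^j-u)\,\phi_j(w)\,t^j .\tag{2.2}
$$
Hence $\psi_v$ vanishes to order at least $2$ along $\mathbb B_v$.

**Claim:** *The set $\Omega=\{v\in\mathcal P:\psi_v\not\equiv0\}$ is open and dense.*

We first deduce the theorem from the claim. Let $v\in V\cap\Omega$. Then $r_v\in U(V)$, so $1,r_v,r_v^2$ induce morphisms $Y_m\to Y_{m_0}$ for a suitable $m$. Choose an integer $b>0$ with $bu\in\mathcal O_M$. By (2.1), $b\psi_v$ descends to an $\mathcal O_M$-linear combination $\psi$ of three morphisms $Y_m\to E$ over $\overline{\mathbb Q}$.

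The map $\psi$ extends to $X_m$, because $X_m$ is smooth and $E$ is an abelian variety. It is non-constant, because $\psi_v$ vanishes on $\mathbb B_v$ but not everywhere. The image of the connected manifold $\mathbb B_v$ is Zariski dense in one component $Z'_v$ of $\psi^{-1}(0)$. Since $\mathbb B\to Y_m$ is a covering map, (2.2) shows that this component has multiplicity at least $2$.

It remains to prove the claim. For each $z$, the value $\psi_v(z)$ is a real-analytic function of $v\in\mathcal P$. So $\Omega$ is open, and it is dense unless it is empty.

Suppose that it is empty. Take any orthogonal $w,v$ with $\langle w,w\rangle=-1$ and $\langle v,v\rangle=1$. The factors $(u^j-1)(u^j-u)$ in (2.2) are non-zero, so
$$
\phi([w+tv])=\alpha+\beta t\qquad(|t|<1)
$$
for some constants $\alpha,\beta$. The same applies to the orthogonal pair $w+\frac12v$, $v+\frac12w$. Thus
$$
\alpha+\beta\,\frac{\frac12+t'}{1+\frac12t'}
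$$
is an affine function of $t'$, which forces $\beta=0$. Since $w$ and $v$ were arbitrary, $d\phi=0$. This is a contradiction. ∎

**Remark 2.2.** An irreducible lattice of higher rank has finite abelianization. So Theorem 1.3 has no analogue for signature $(r,s)$ with $r,s\ge2$, or for Hilbert and Siegel modular varieties. This is why the method is confined to signature $(n,1)$.

## §3 Heights on the ball quotient $Y_3$

In this section we assume (abc). Write $Y=Y_3$ and $X=X_3$. Fix a number field $k\supset M$ over which they are defined, and an ample height $h_X$ coming from a projective embedding over $k$.

A point $x\in Y(\overline{\mathbb Q})$ is *of type $(d,S)$* if its triple has a model over a field $K\supset M$ such that $[K:\mathbb Q]\le d$, the field $K$ is unramified outside $S$, and the model has good reduction outside $S$.

A real function $F$, defined on the algebraic points of a dense open subset of $Y$, is *small* if there is a proper closed subset $W\subset Y$ with the following property. For every $d$ and $\varepsilon>0$ there is $c$ such that
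$$
F(x)\le\varepsilon h_X(x)+c\,\rho(S)\tag{3.1}
$$
for all $S$ and all $x\notin W$ of type $(d,S)$. Bounded functions are small, and so are sums of small functions.

For $v\in V\cap\Omega$, let $Z_v\subset X$ be the image of $Z'_v$. Let $D_v$ be the sum of the distinct conjugates of $Z_v$ over $k$. It is a prime divisor of the $k$-variety $X$.

**Lemma 3.1.** *The function $h_{D_v}$ is small.*

*Proof.* Let $m$ and $\psi$ be as in Theorem 2.1, and let $\pi:X_m\to X$ be the covering. Let $k'$ be a number field over which $X_m$, $\pi$, $\psi$ and $Z'_v$ are defined.

Let $x$ be of type $(d,S)$, with model $A/K$. Every point $x'\in\pi^{-1}(x)$ is rational over $K'=k'K(A[m])$. By Lemma 1.1, this field has bounded degree and $\operatorname{disc}(K')\le c\rho(S)$. Suppose that $x\notin\pi(\psi^{-1}(0))$. Lemma 1.2, applied with the ample height $h_X\circ\pi$, gives
$$
h_{Z'_v}(x')\le\varepsilon h_X(x)+c\rho(S)
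$$
for every such $x'$.

The divisor $\pi^*Z_v$ is the sum of the distinct translates of $Z'_v$ under the Galois group of $\pi$. Adding the corresponding inequalities shows that $h_{Z_v}$ is small. The group $\operatorname{Gal}(\overline{\mathbb Q}/k)$ preserves $h_X$ and the type of a point. So the same holds for each conjugate of $Z_v$. ∎

**Theorem 3.2.** *There is a proper closed subset $W\subset Y$ such that $h_X(x)\le c(d)\rho(S)$ for all $x\notin W$ of type $(d,S)$.*

*Proof.* Let $\mathcal F$ be the set of $f\in k(X)$ for which $x\mapsto h(f(x))$ is small. The elementary bounds for the heights of sums, products, inverses and roots of polynomials show that $\mathcal F$ is a field containing $k$, and that it is algebraically closed in $k(X)$.

Outside the support of $\operatorname{div}f$ we have $h(f(x))\le h_{(f)_\infty}(x)+O(1)$. By Lemma 3.1, therefore,
$$
f\in\mathcal F\quad\text{whenever $\operatorname{div}f$ is supported on divisors }D_v .\tag{3.2}
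$$

We show that $\mathcal F=k(X)$. Let $f_1,\dots,f_t$ be a transcendence basis of $\mathcal F/k$, and suppose that $t<n$. Consider the dominant rational map $q=(f_1,\dots,f_t):X\dashrightarrow\mathbb A^t$. Call a prime divisor *horizontal* if $q$ is defined at its generic point and maps it dominantly to $\mathbb A^t$.

Infinitely many distinct $D_v$ are horizontal. To see this, take finitely many prime divisors. Choose $z\in\mathbb B$ whose image lies on none of them, and at which $q$ is defined and submersive. Since $\ker dq_z\ne0$, there is $v_0\in\mathcal P$ such that $\mathbb B_{v_0}$ passes through $z$ and its tangent space there does not contain $\ker dq_z$. Then $q|_{\mathbb B_{v_0}}$ is submersive at $z$.

For $v$ near $v_0$, the ball $\mathbb B_v$ contains a point near $z$ at which $q|_{\mathbb B_v}$ is submersive. The set $V\cap\Omega$ is dense in $\mathcal P$, so we may take $v$ in it. Then $D_v$ is horizontal and differs from the given divisors.

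The Picard group of the $k$-variety $X$ is finitely generated, by the Mordell–Weil and Néron–Severi theorems. Hence some non-zero integral combination of distinct horizontal divisors $D_v$ is the divisor of a function $f\in k(X)$. By (3.2), $f$ is algebraic over $k(f_1,\dots,f_t)$. But the valuation of a horizontal divisor is trivial on $k(f_1,\dots,f_t)$, and so it vanishes on $f$. This is a contradiction.

Thus $t=n$ and $\mathcal F=k(X)$. In particular the ratios of the projective coordinates on $X$ belong to $\mathcal F$, so $h_X$ is small. Taking $\varepsilon=\frac12$ in (3.1) gives the theorem. ∎

We now remove the exceptional set and prove Theorem 0.2.

**Theorem 3.3.** *Let $(A,\lambda)$ be of Picard type over $K$, with $\dim A\le g$, $\deg\lambda\le\delta$ and $[K:\mathbb Q]\le d$. Suppose that $K$ is unramified outside $S$ and that $A$ has good reduction outside $S$. Then*
$$
h_F(A)\le c(\mathcal O,g,\delta,d)\,\rho(S).
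$$

*Proof.* By Lemma 1.1 we may enlarge $K$ so that the Picard triple is defined over it. We may also assume that $K$ contains a fixed field of definition of $E$, and that $S$ contains the bad primes of $E$. This multiplies $d$ and $\rho(S)$ by bounded factors.

The curve $E$ carries actions of signature $(1,0)$ and $(0,1)$. After multiplying $A$ by at most three copies of $E$, we may assume that the signature is $(n,1)$ with $n\ge2$. The moduli space has finitely many components. So it suffices to bound $h_F(A_x)$ for points $x$ of type $(d,S)$ on one of them, which we call $Y$.

Let $W$ be as in Theorem 3.2. For $\gamma\in U(V)$ and a suitable $m$, let $p_\gamma,q_\gamma:Y_m\to Y$ be the finite étale maps induced by $1$ and $\gamma$. The set
$$
U_\gamma=p_\gamma\bigl(q_\gamma^{-1}(Y\setminus W)\bigr)
$$
is Zariski open. The group $U(V)$ is dense in $U(n,1)$, so all its orbits in $\mathbb B$ are dense. Hence the $U_\gamma$ cover $Y$, and we can fix finitely many of them which do so.

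Let $x$ lie in one of these $U_\gamma$. Then there are a point $x_1\notin W$ and an isogeny $A_x\to A_{x_1}$ of bounded degree. Its kernel lies in $A_x[m_1]$ for a fixed $m_1$. By Lemma 1.1, $x_1$ is of type $(d_1,S\cup S_1)$, where $d_1$ and $S_1$ do not depend on $x$ or $S$. Theorem 3.2 and Lemma 1.1 now give
$$
h_F(A_x)\le h_F(A_{x_1})+O(1)=O(h_X(x_1))=O(\rho(S)).\qquad∎
$$

## §4 Bounding torsion and small points of Mordell–Weil groups

The bound of Theorem 3.3 involves the discriminant of $K$. To eliminate it, we pass to abelian subvarieties of a Weil restriction. For an abelian variety $B/\mathbb Q$, let $S_B$ be its set of bad primes.

Let $\mathcal C(N)$ be the class of polarized abelian varieties $(B,\lambda)$ over $\mathbb Q$ with the following two properties.

- We have $\deg\lambda\le N$.
- Over $\overline{\mathbb Q}$, the pair $(B,\lambda)$ is a polarized abelian subvariety of a product $\prod A_i$ of Picard triples of total dimension at most $N$.

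Let $p_i:B\to A_i$ be the projections. Let $A_i'$ be the smallest $\mathcal O$-stable abelian subvariety containing $p_i(B)$. Constants in this section may depend on $\mathcal O$.

**Lemma 4.1.** *Assume (abc). For $B\in\mathcal C(N)$, the heights $h_F(A_i')$ and $h_F(B)$ are at most $c(N)\rho(S_B)$.*

*Proof.* Write $\mathcal O=\mathbb Z[\omega]$. Then $A_i'$ is the image of
$$
f:B^2\to A_i,\qquad f(x,y)=p_i(x)+\omega\,p_i(y).
$$
With the induced polarization it is a Picard triple.

Let $L$ and $L_i$ be the classes of the polarizations of $B^2$ and $A_i$. Since $\omega^*L_i=|\omega|^2L_i$, the class $c_0L-f^*L_i$ is nef for $c_0=2|\omega|^2$. Put $a=\dim A_i'$, $b=\dim B^2$ and $G=\ker f$. Then
$$
(L_i^a\cdot A_i')\,(L^{b-a}\cdot G)=(f^*L_i)^a\cdot L^{b-a}\le c_0^a\,L^b .
$$
So the degree of the polarization of $A_i'$ is bounded, and so is the number $m$ of components of $G$.

The identity component $G^0$ is the image of an endomorphism of $B^2$, so it is defined over $\mathbb Q(B[3])$. Since $G^0$ is divisible, $G=G^0+G[m]$. Hence $A_i'\simeq B^2/G$ has a model over $\mathbb Q(B[3m])$ with good reduction outside $S_B$. Theorem 3.3 gives the bound for $h_F(A_i')$.

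Let $B^\perp$ be the complement of $B$ in $\prod A_i'$. The isogeny $B\times B^\perp\to\prod A_i'$ has degree $\#(B\cap B^\perp)\le\deg\lambda$. The bound for $h_F(B)$ follows from Lemma 1.1(3). ∎

**Proposition 4.2.** *Assume (abc). For every $N$ there is $C$ with the following property. Let $(B,\lambda)\in\mathcal C(N)$ and $P\in B(\mathbb Q)$. Then there are an integer $1\le j\le C$ and an abelian subvariety $B_1\subset B$ over $\mathbb Q$, possibly $0$ or $B$, such that*
$$
jP\in B_1,\qquad\deg(\lambda|_{B_1})\le C,\qquad\rho(S_{B_1})\le C\bigl(1+\hat h_\lambda(P)\bigr).
$$

*Proof.* We use induction on $\dim B$, for all $N$ at once. The case $B=0$ is trivial. By Lemma 4.1 we have $\max(1,h_F(B))\le c\rho(S_B)$. Apply Bad Reduction Lemma 5.1 with $\varepsilon=1/(2c)$.

In case (1) of that lemma, a bounded multiple of $P$ lies in a proper abelian subvariety belonging to $\mathcal C(N')$, where $N'$ depends only on $N$. We apply the induction hypothesis to it.

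In case (2), we get $\rho(S_B)\le\frac12\rho(S_B)+C(1+\hat h_\lambda(P))$. We then take $B_1=B$ and $j=1$. ∎

**Theorem 4.3.** *Assume (abc). Let $(A,\lambda)$ be non-zero and of Picard type over $K$, with $\dim A\le g$, $\deg\lambda\le\delta$ and $[K:\mathbb Q]\le d$. Then $\#A(K)_{\rm tors}\le C$. Moreover*
$$
\max(1,h_F(A))\le C\,\hat h_\lambda(P)
$$
*for every $P\in A(K)$ with $\mathcal O\cdot P$ Zariski dense in $A$. Here $C$ depends only on $\mathcal O,g,\delta,d$.*

*Proof.* After an extension of bounded degree, $\lambda$ is defined over $K$. Put $B=\operatorname{Res}_{K/\mathbb Q}A$. Then $B(\mathbb Q)=A(K)$ and $B_{\overline{\mathbb Q}}=\prod_\sigma A^\sigma$. With the product polarization, $B$ belongs to $\mathcal C(N)$ for a bounded $N$. The Néron–Tate height on $B(\mathbb Q)$ is $[K:\mathbb Q]$ times that on $A(K)$. Given $P\in A(K)$, let $j$ and $B_1$ be as in Proposition 4.2.

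Suppose that $P$ is torsion. Then $\rho(S_{B_1})$ is bounded, so $B_1$ has good reduction at an odd prime $\ell$ of bounded size. The group $B_1(\mathbb Q)_{\rm tors}$ injects into $B_1(\mathbb F_\ell)$, which has at most $(1+\sqrt\ell)^{2N}$ elements. So the order of $P$ is bounded. Since $A(K)_{\rm tors}$ is generated by $2g$ elements, its order is bounded too.

Suppose now that $\mathcal O\cdot P$ is Zariski dense. Then the smallest $\mathcal O$-stable abelian subvariety of $A$ containing the projection of $B_1$ is $A$ itself. Lemma 4.1, applied to $B_1$, gives
$$
h_F(A)\le c\,\rho(S_{B_1})\le C\bigl(1+\hat h_\lambda(P)\bigr).
$$
It remains to bound $\hat h_\lambda(P)$ below by a positive constant. If $\hat h_\lambda(P)\le1$, then $\rho(S_{B_1})$ is bounded. By Faltings' finiteness theorem [Fa], the polarized variety $B_1/\mathbb Q$ then belongs to a fixed finite set. The point $jP\in B_1(\mathbb Q)$ is not torsion, so its height is bounded below by a positive constant. ∎

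## §5 A lemma on bad reduction

The following lemma was used in Proposition 4.2. It is unconditional and applies to arbitrary abelian varieties.

**Lemma 5.1.** *For every $N$ and $\varepsilon>0$ there is $C$ with the following property. Let $(B,\lambda)$ be a polarized abelian variety over $\mathbb Q$ with $1\le\dim B\le N$ and $\deg\lambda\le N$. Let $P\in B(\mathbb Q)$. Then one of the following holds.*

1. *There are an integer $1\le j\le C$ and an abelian subvariety $B_1\ne B$ over $\mathbb Q$ with $jP\in B_1$ and $\deg(\lambda|_{B_1})\le C$.*
2. $\rho(S_B)\le\varepsilon\max(1,h_F(B))+C\bigl(1+\hat h_\lambda(P)\bigr)$.

*Proof.* Put $g=\dim B$ and $h=\max(1,h_F(B))$. The positive constants $c_1,c_2,\dots$ depend only on $N$.

Choose an isogeny $u:B\to A$ of degree $e=\sqrt{\deg\lambda}$ and a symmetric principal line bundle $L$ on $A$ such that $u^*L$ represents $\lambda$. These are defined over a field $K$ of degree at most $c_1$, over which $A$ is semistable.

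Rigidify $L$ at the origin and give it the canonical metric at every place. For a section $s$, let $\|s\|_v$ be its supremum norm on $A(\mathbb C_v)$. Absolute values extend the usual ones on $\mathbb Q$. We write $\sum'_v$ for a sum over places with weights $[K_v:\mathbb Q_v]/[K:\mathbb Q]$.

Let $\theta$ be a non-zero section of $L$, and let $\Phi_v$ be the geometric component group of $A$ at $v$. We need two known estimates:
$$
{\sum_v}'\log\|\theta\|_v\le c_2h,\tag{5.1}
$$
$$
\sum_{v\ \mathrm{bad\ for}\ A}(\#\Phi_v)^{1/g}\log Nv\le c_3h.\tag{5.2}
$$

For (5.1), first use $L^2$-norms at the infinite places. By Bost's formula the sum is then $\frac12h_F(A)$ plus a constant depending on $g$ ([Bo]; see also [dJS]). Let $r_v$ be the minimum of $1$ and the length of the shortest period. By the mean value inequality, the supremum norm is $O(r_v^{-g})$ times the $L^2$-norm. The matrix lemma [Au] gives $\sum'_{v\mid\infty}r_v^{-2}=O(h)$, and (5.1) follows.

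For (5.2), Theorems A and B of [dJS] give $\sum_v I_v\log Nv=O(h)$. Here $I_v$ is the mean of the monodromy quadratic form over its Voronoi cell. At a bad place this form has rank $r$ with $1\le r\le g$, and determinant $\#\Phi_v$. Comparing the cell with a ball of the same volume gives $I_v\gg(\#\Phi_v)^{1/r}$.

By (5.2) we can choose $n_0=n_0(N,\varepsilon)$ so that the places with $\#\Phi_v>n_0$ satisfy $\sum\log Nv\le\frac\varepsilon2h$. Let $S'$ be the set of primes in $S_B$ lying below no such place. It remains to prove that either (1) holds or
$$
\sum_{\ell\in S'}\log\ell\le\frac\varepsilon2h+C\bigl(1+\hat h_\lambda(P)\bigr).\tag{5.3}
$$
Put $Q=n_0!\,P$. Above each prime of $S'$, the point $u(Q)$ reduces into the identity component. Let $D=m^2$ be a large square, to be chosen in terms of $N$ and $\varepsilon$.

Let $W_j\subset B_{\overline{\mathbb Q}}$ be the intersection of all effective divisors of numerical class $D\lambda$ which contain $0,Q,\dots,jQ$. If there is no such divisor, put $W_j=B$. These sets are defined over $\mathbb Q$, and
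$$
W_j\cup(W_j+Q)\subset W_{j+1}.
$$
By Bézout's inequality, the components of any intersection of divisors of class $D\lambda$ have total $D\lambda$-degree at most $\nu=(D\lambda)^g$.

List the numbers of components of $W_j$ of dimensions $g,g-1,\dots,0$. This list increases lexicographically whenever $W_j\ne W_{j+1}$. Hence $W_j=W_{j+1}$ for some $j<J$, where $J=(\nu+1)^{g+1}$. Call this set $W$. It satisfies $W+Q\subset W$.

Suppose first that $W_J\ne B$. The stabilizer
$$
G=\{y:y+W\subset W\}=\bigcap_{w\in W}(W-w)
$$
is an algebraic subgroup defined over $\mathbb Q$. It contains $Q$ and is contained in $W$. It is also an intersection of divisors of class $D\lambda$. So both the degree of $G^0$ and the number of components of $G$ are bounded. Thus (1) holds with $B_1=G^0$.

Suppose from now on that $W_J=B$. Put
$$
\Sigma=\{u(jQ):0\le j\le J\},\qquad H=H^0(A,L^D),\qquad R=\dim H=D^g.
$$
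No non-zero element of $H$ vanishes on $\Sigma$. So there are $x_1,\dots,x_R\in\Sigma$ such that evaluation at these points is bijective on $H$.

The section $[m]^*\theta\in H$ has the same supremum norms as $\theta$. The theta group of $L^D$ acts irreducibly on $H\otimes\overline{\mathbb Q}$. It is generated by scalars and elements of finite order, and the latter act by isometries at every place. Hence, over a finite extension of $K$, there is a basis $s_1,\dots,s_R$ of $H$ with $\|s_i\|_v=\|\theta\|_v$ at all places.

The determinant $\Delta=\det(s_i(x_j))$ is a non-zero element of $\bigotimes_j x_j^*L^D$. Therefore
$$
{\sum_v}'\log\|\Delta\|_v=-D\sum_j\hat h_L(x_j)\ge-RD\,(J\,n_0!)^2\,\hat h_\lambda(P).\tag{5.4}
$$
We have $\|\Delta\|_v\le\|\theta\|_v^R$ at finite places and $\|\Delta\|_v\le R!\,\|\theta\|_v^R$ at infinite places. Above $S'$ there is a better bound.

**Claim:** *Let $D\ge c_4$, $\ell\in S'$ and $v\mid\ell$. There is a subspace $H'\subset H\otimes\mathbb C_v$ of dimension at least $2^{-g}R$ such that*
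$$
\|s(x)\|\le\ell^{-c_5D}\|s\|_v\qquad(s\in H',\ x\in\Sigma).
$$

Assume the claim. Compute $\Delta$ in a basis of $H\otimes\mathbb C_v$ which extends a basis of $H'$ and is arbitrarily close to orthogonal. This gives
$$
\|\Delta\|_v\le\ell^{-c_6DR}\,\|\theta\|_v^R\qquad(v\mid\ell,\ \ell\in S').
$$
Combining these bounds with (5.1) and (5.4), and dividing by $R$, we find
$$
c_6D\sum_{\ell\in S'}\log\ell\le c_2h+\log R+D\,(J\,n_0!)^2\,\hat h_\lambda(P).
$$
This is (5.3) once $D\ge2c_2/(c_6\varepsilon)$.

To prove the claim, we work over the completed maximal unramified extension of $K_v$. Its uniformizer $\varpi$ satisfies $|\varpi|\le\ell^{-1/c_1}$.

*Suppose that $A$ has good reduction at $v$.* Then so does $B$. Let $\bar A$ and $\bar B$ be the special fibres. The inertia group of $\mathbb Q_\ell$ acts on $\bar B$, preserving the polarization and fixing the reduction of $Q$. Since $\ell\in S_B$, some element acts as an automorphism $\gamma\ne1$ ([ST, §2]).

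Let $\hat u:A\to B$ satisfy $\hat uu=e$. The homomorphism $\alpha=(\gamma-1)\hat u:\bar A\to\bar B$ is non-zero and kills the reduction of $\Sigma$. Put $L_B=u^*L$. Numerically,
$$
(\gamma-1)^*L_B+(\gamma+1)^*L_B\equiv4L_B,\qquad\hat u^*L_B\equiv e^2L .
$$
So for $k=12e^2+1$, the bundle $L^k\otimes\alpha^*L_B^{-3}$ on $\bar A$ is ample, and has a non-zero section.

The very ample bundle $L_B^3$ has a section which vanishes at $0$ but not on all of $\alpha(\bar A)$. Multiplying its pullback by the previous section gives a non-zero section of $L^k$ on $\bar A$ which vanishes on the reduction of $\Sigma$. Lift it to a section $a$ on the abelian scheme. Then $\|a\|_v=1$, and $\|a(x)\|\le|\varpi|$ for $x\in\Sigma$.

The supremum norm is multiplicative, because $\bar A$ is integral. With $i=\lfloor D/2k\rfloor$, the space
$$
H'=a^i\,H^0(A_{\mathbb C_v},L^{D-ik})
$$
therefore has the required properties for $D\ge4k$.

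*Suppose that $A$ has bad reduction at $v$.* We use Raynaud's uniformization and the Fourier expansions of theta functions ([BL], [FRSS]). We have $A^{\rm an}=\tilde A/\Pi$, where $\tilde A$ is an extension of an abelian variety with good reduction by a torus of dimension $r\ge1$. The lattice $\Pi$ has rank $r$ and carries the monodromy form, which is integral and positive definite. Write $|\cdot|_\Pi$ for the associated Euclidean norm.

The principal polarization identifies $\Pi$ with the character group of the torus. It also gives a tropicalization map $\operatorname{trop}:\tilde A(\mathbb C_v)\to\Pi_{\mathbb R}$ with dense image. The points of $\Sigma$ lie in the identity component, so they lift to points with $\operatorname{trop}=0$.

Each $s\in H\otimes\mathbb C_v$ has an expansion $s=\sum_{y\in\Pi}s_y$ into eigenvectors for the torus. Each $s_y$ lies in a space of dimension $D^{g-r}$. The canonical metric differs from the model metric on $\tilde A$ by a factor $|\varpi|^{q(\operatorname{trop})}$, where $q$ is a quadratic polynomial with leading part $\frac D2|w|_\Pi^2$. Completing the square gives
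$$
\sup_{\operatorname{trop}z=w}\|s(z)\|=\max_{y\in\Pi}\ a_y(s)\,|\varpi|^{\frac D2|w-w_y|_\Pi^2},\qquad w_y=w_0-\frac yD .\tag{5.5}
$$
Here $w_0$ is independent of $s$, and $a_y(s)$ is a positive multiple of the norm of $s_y$. In particular $a_y(s)\le\|s\|_v$.

Let $H'$ consist of those $s$ for which $s_y=0$ whenever $|w_y|_\Pi<\frac18$. The points $w_y$ are at mutual distance at least $1/D$. So for $D\ge4$ there are at most $(1+D/4)^r\le(D/2)^r$ such $y$, and $H'$ has codimension at most $R/2$. For $s\in H'$ and $x\in\Sigma$, formula (5.5) with $w=0$ gives
$$
\|s(x)\|\le|\varpi|^{D/128}\,\|s\|_v .
$$
This proves the claim and the lemma. ∎

## References

[Ab] D. Abramovich, *A linear lower bound on the gonality of modular curves*, Int. Math. Res. Notices (1996).

[AMRT] A. Ash, D. Mumford, M. Rapoport, Y.-S. Tai, *Smooth compactifications of locally symmetric varieties*, 2nd ed., Cambridge, 2010.

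[Au] P. Autissier, *Un lemme matriciel effectif*, Math. Z. 273 (2013).

[BG] E. Bombieri, W. Gubler, *Heights in Diophantine geometry*, Cambridge, 2006.

[BL] S. Bosch, W. Lütkebohmert, *Degenerating abelian varieties*, Topology 30 (1991).

[Bo] J.-B. Bost, *Périodes et isogénies des variétés abéliennes sur les corps de nombres*, Séminaire Bourbaki, exp. 795.

[CT] A. Cadoret, A. Tamagawa, *Uniform boundedness of $p$-primary torsion of abelian schemes*, Invent. Math. 188 (2012).

[DG] H. Darmon, A. Granville, *On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$*, Bull. London Math. Soc. 27 (1995).

[dJS] R. de Jong, F. Shokrieh, *Faltings height and Néron–Tate height of a theta divisor*, Compos. Math. 158 (2022).

[DR1] M. Dimitrov, D. Ramakrishnan, *Arithmetic quotients of the complex ball and a conjecture of Lang*, Doc. Math. 20 (2015).

[DR2] M. Dimitrov, D. Ramakrishnan, *Uniform irreducibility of Galois action on the $\ell$-primary part of abelian 3-folds of Picard type*, preprint.

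[EIP] *On effective integral points in abelian varieties minus several ample divisors*, arXiv:2612.40668.

[El] N. Elkies, *ABC implies Mordell*, Int. Math. Res. Notices (1991).

[Fa] G. Faltings, *Endlichkeitssätze für abelsche Varietäten über Zahlkörpern*, Invent. Math. 73 (1983).

[Fr] G. Frey, *Links between solutions of $A-B=C$ and elliptic curves*, Lecture Notes in Math. 1380 (1989).

[FRSS] T. Foster, J. Rabinoff, F. Shokrieh, A. Soto, *Non-Archimedean and tropical theta functions*, Math. Ann. 372 (2018).

[GG] Z. Gao, K. Gu, *Uniformity in rational torsion and small points on abelian varieties*, arXiv:2608.22285.

[Gr] A. Granville, *ABC allows us to count squarefrees*, Int. Math. Res. Notices (1998).

[HS] M. Hindry, J. Silverman, *The canonical height and integral points on elliptic curves*, Invent. Math. 93 (1988).

[Ka] D. Kazhdan, *Some applications of the Weil representation*, J. Analyse Math. 32 (1977).

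[Li] Y. Liu, *Fourier–Jacobi cycles and arithmetic relative trace formula*, Camb. J. Math. 9 (2021).

[LY] N. Looper, J. W. Yap, *Uniform boundedness of small points on abelian varieties over function fields*, arXiv:2603.23396.

[Me] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).

[MR] V. K. Murty, D. Ramakrishnan, *The Albanese of unitary Shimura varieties*, in *The zeta functions of Picard modular surfaces*, Montréal, 1992.

[NS] K. V. Nguyen, M.-H. Saito, *$d$-gonality of modular curves and bounding torsions*, arXiv preprint, 1996.

[Pi] R. Pink, *Arithmetical compactification of mixed Shimura varieties*, Bonner Math. Schriften 209 (1990).

[Sh] G. Shimura, *On analytic families of polarized abelian varieties and automorphic functions*, Ann. of Math. 78 (1963).

[Si] A. Silverberg, *Fields of definition for homomorphisms of abelian varieties*, J. Pure Appl. Algebra 77 (1992).

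[ST] J.-P. Serre, J. Tate, *Good reduction of abelian varieties*, Ann. of Math. 88 (1968).

[UY] E. Ullmo, A. Yafaev, *Points rationnels des variétés de Shimura: un principe du « tout ou rien »*, Math. Ann. 348 (2010).

[Vo] P. Vojta, *A more general abc conjecture*, Int. Math. Res. Notices (1998).
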